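# Deletion to any minor-closed class in single-exponential time

Claude

*Autonomous unpublished manuscript*

## Abstract

For every minor-closed graph class $\mathcal H$, we give a deterministic $2^{O(k)}n^{O(1)}$-time algorithm that decides whether deleting at most $k$ vertices, or edges, puts a graph into $\mathcal H$. The best previous dependence on $k$ was $2^{O(k\log k)}$ for planar graphs and $2^{\mathrm{poly}(k)}$ in general. The main ingredient is a counting theorem: from a graph with $t$ boundary vertices, $k$ deletions can produce only $2^{O(t+k)}$ inequivalent members of $\mathcal H$. We also obtain the same running time for edge contraction to every minor-closed class of bounded treewidth, answering the questions of Krithika, Misra and Tale.

## 1. Introduction

A basic question about graph modification is which target classes admit single-exponential algorithms, that is, running time $2^{O(k)}n^{O(1)}$ for $k$ modifications. For vertex deletion to a minor-closed class $\mathcal H$, the best bounds known to us are these.

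| Class $\mathcal H$ | Dependence on $k$ | Source |
|---|---|---|
| bounded treewidth | $2^{O(k)}$ | Fomin et al. [7], Kim et al. [12] |
| planar | $2^{O(k\log k)}$ | Jansen, Lokshtanov, Saurabh [10] |
| bounded genus | $2^{O(k^2\log k)}$ | Kociumaka, Pilipczuk [13] |
| arbitrary | $2^{\mathrm{poly}(k)}$ | Sau, Stamoulis, Thilikos [22], Morelle et al. [17] |

Morelle, Sau and Thilikos [18] extended the last bound to other operations, including edge deletion.

For edge contraction, single-exponential algorithms are known for paths and trees (Heggernes et al. [9]) and for cacti (Krithika, Misra and Tale [15]). The latter authors ask for such algorithms for outerplanar graphs, series-parallel graphs, and graphs of treewidth at most $\eta$.

We prove three theorems. Throughout, $\mathcal H$ is fixed, and all hidden constants, including the degrees of polynomials, may depend on it.

**Theorem 1.** Let $\mathcal H$ be minor-closed. Given a graph $G$, a set $\Omega\subseteq V(G)\cup E(G)$ and an integer $k$, one can find $S\subseteq\Omega$ with $|S|\le k$ and $G-S\in\mathcal H$, or decide that none exists, in deterministic time $2^{O(k)}n^{O(1)}$.

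In particular, Vertex Planarization and Edge Planarization are single-exponential.

For graphs $G,G'$ containing a vertex set $T$, the *boundary*, write $G\equiv_T G'$ if
$$G\cup C\in\mathcal H\iff G'\cup C\in\mathcal H$$
for every graph $C$ that meets $G$ and $G'$ only in $T$. Dynamic programming over the classes of this relation takes time $2^{O(t\log t)}n$ on graphs of treewidth $t$ [2]. For planarity there really are $2^{\Omega(t\log t)}$ classes, which is the bottleneck in [10]. We show that few of them can be reached from one graph.

**Theorem 2.** Let $G$ be any graph and $T\subseteq V(G)$. The graphs $G-S\in\mathcal H$ with $S\subseteq (V(G)\setminus T)\cup E(G)$ and $|S|\le k$ lie in $2^{O(|T|+k)}$ classes of $\equiv_T$.

The third theorem answers the questions of [15].

**Theorem 3.** Let $\mathcal H$ be minor-closed and of bounded treewidth. One can decide in deterministic time $2^{O(k)}n^{O(1)}$ whether contracting at most $k$ edges of $G$ yields a graph in $\mathcal H$.

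We do not settle contraction to classes of unbounded treewidth. Our polynomial factors are also worse than the linear and quadratic ones in [10, 17].

**Outline.** Sections 3 and 4 show that a long sequence of connected separators can be thinned to a cut of constant size without affecting membership in $\mathcal H$. This uses a planarity-free relative of the combing lemma of Golovach, Stamoulis and Thilikos [8].

Section 5 proves Theorem 2. Following Baste, Sau and Thilikos [2], we delete irrelevant parts to create small separators. Describing the resulting decomposition for one solution takes too many bits. We therefore let many solutions share each level of the decomposition, and divide its cost among them.

Section 6 gives an algorithm that is single-exponential in $k$ plus the treewidth. Section 7 reduces the treewidth to $O(k)$, as [10] did for planarity. Section 8 treats contraction.

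## 2. Preliminaries

Graphs are finite and simple, and $O^*$ hides polynomial factors. An *element* is a vertex or an edge. For a set $S$ of elements, $V(S)$ consists of its vertices and the ends of its edges. We say that $S$ *touches* $U$ if $V(S)\cap U\ne\emptyset$. A *linkage* is a union of vertex-disjoint paths.

We may assume that $\mathcal H$ is nonempty and is not the class of all graphs. We use the following known results.

**(T1)** There is a finite family $\mathcal F$ such that $G\in\mathcal H$ if and only if $G$ contains no subdivision of a member of $\mathcal F$. This follows from the Graph Minor Theorem [21, XX], since containing a given minor means containing one of finitely many topological minors. Fix $h$ such that $K_h\notin\mathcal H$ and all members of $\mathcal F$ have at most $h$ vertices.

**(T2)** For some integer $\alpha$, every $K_h$-minor-free graph on $n$ vertices has at most $\alpha n$ edges [16]. It also has pathwidth $O(\sqrt n)$, by the separator theorem [1].

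**(T3)** Disjoint paths between a fixed number of given pairs can be found in polynomial time [21, XIII]. Hence so can a subdivision of a fixed graph, with restrictions on the positions of its branch vertices.

**(T4)** For every $\ell$ there is $w(\ell)$ with the following property. If a linkage of at most $\ell$ paths spans $G$, and no other linkage in $G$ has the same pairs of ends, then $\mathrm{tw}(G)<w(\ell)-1$ [21, XXI].

**(T5)** In time $O^*(2^{O(r)})$ one can find a tree decomposition of width $O(r)$ or conclude that $\mathrm{tw}(G)>r$ [14]. In a $K_h$-minor-free graph, a grid minor, and hence a wall, of order $\Omega(\mathrm{tw}(G))$ exists [4] and can be found in polynomial time [5].

**(T6)** There is a constant $a_0$ with the following property. Given a $K_h$-minor-free graph $G$ and a wall whose order is a sufficiently large constant times $r$, one can find in polynomial time a set $A$ with $|A|\le a_0$ and an $r$-subwall $W$ that is flat in $G-A$ [11]. We use only one consequence of flatness. Let $Q$ be a path in $G-A$ with both ends in $W$, otherwise disjoint from $W$, and with one end off the outer cycle. Then $W\cup Q$ has no two disjoint paths joining the two pairs of opposite corners.

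**(T7)** Let $\mathcal K$ be a polynomial-time recognizable family of connected vertex sets, closed under connected supersets, with at most $\nu$ pairwise disjoint members. In any tree decomposition one can find at most $\nu$ bags that meet all members. To do so, repeatedly take a lowest node whose subtree contains a member not yet met.

**Profiles.** The relation $\equiv_T$ is preserved by adding the same graph along $T$ and by shrinking $T$.

The *profile* of $(G,T)$ lists the graphs $J$, consisting of $T$ and at most $h$ unlabelled further vertices, such that $G$ contains a subdivision of $J$ in which each vertex of $T$ represents itself. Equal profiles imply equivalence. Indeed, if $G\cup C$ contains a subdivision of a member of $\mathcal F$, its part in $G$, together with $T$, is a subdivision of such a $J$. That part can be replaced by a subdivision of $J$ in $G'$. The same argument works if vertices of $T$ are identified when $C$ is added.

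For bounded $|T|$ there are $O(1)$ profiles, and they are computable in polynomial time by (T3).

## 3. Cutting a sleeve

A *sleeve* of length $p$ in $G$ consists of disjoint nonempty connected vertex sets $B_1,\dots,B_p$, the *layers*, and a set $A$ of *apices* disjoint from $B=\bigcup_i B_i$, such that

- no edge joins $B_i$ and $B_j$ when $|i-j|>1$;
- $N(B_i)\subseteq B\cup A$ when $1<i<p$.

For an interval $I$ of indices, let $B_I=\bigcup_{i\in I}B_i$. An *$I$-strand* of a linkage $L$ is a component of $L[B_I]$ that meets the first and the last layer of $I$. It then meets every layer of $I$. A *rerouting* of $L$ is a linkage in $L\cup G[B]$ with the same pairs of ends.

**Lemma 4.** Consider a sleeve without apices and a linkage of at most $\ell$ paths with no ends in $B$. Let $w=w(\ell)$. In polynomial time one can find a rerouting with fewer than $w$ $I$-strands for every interval $I$ of length at least $w$.

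*Proof.* Call an edge *free* if both its ends lie in one layer. Using (T3), choose a rerouting $L$ whose set of non-free edges is inclusion-minimal. Suppose it has $w$ $I$-strands, where $|I|\ge w$.

In $L\cup\bigcup_{i\in I}G[B_i]$, contract all free edges of $L$. Then contract further free edges so that each vertex of $B_I\setminus V(L)$ is absorbed into a vertex of the linkage, without merging two linkage vertices. The image $L^*$ of $L$ spans the resulting graph $G^*$.

Another linkage in $G^*$ with the same ends would omit an edge of $L^*$. It would lift to a rerouting that uses a proper subset of the non-free edges of $L$. So there is none, and $\mathrm{tw}(G^*)<w-1$ by (T4).

However, the images of the $w$ strands are disjoint, the images of $w$ layers of $I$ are disjoint, and every strand meets every layer. The unions of a strand and a layer form a bramble of order at least $w$. Hence $\mathrm{tw}(G^*)\ge w-1$, a contradiction. ∎

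**Gates.** Fix $\ell$, and put $w=w(\ell)$, $w'=w(w)$ and $\lambda=2w+w'$. A *window* is an interval of $\lambda$ layers. It has $w$ left layers, $w'$ middle layers and $w$ right layers.

In the subgraph induced by a window, choose as many disjoint paths from its first to its last layer as possible, but at most $w$. Call them *rails*. By Lemma 4, applied to the middle layers, we may assume that they have fewer than $w'$ middle strands.

Let $P$ consist of the left layers and those components of the rails within the middle layers that miss the last middle layer. Let $Q$ be the rest of the window. Every rail edge between $P$ and $Q$ leaves a middle strand, so there are at most $2w'$ such edges. Call them *open*, and call all other $P$–$Q$ edges *closed*.

These data form the *$\ell$-gate* of the window. The gate depends only on the subgraph induced by the window and is computable in polynomial time. A subgraph *respects* the gate if it has no closed edge.

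**Lemma 5.** For every $\ell$ there is a function $f$ with the following property. Consider a sleeve of length $f(z)$ without apices, and a linkage $L$ of at most $\ell$ paths with no ends in $B$. There is an interval of length $z$ in which every $\ell$-gate is respected by some rerouting of $L$.

*Proof.* Reroute $L$ by Lemma 4, and let $q(I)$ be its number of $I$-strands. If $J\subseteq I$, every $I$-strand contains a $J$-strand, so $q(J)\ge q(I)$.

*Step 1: a stable interval.* Put
$$F(d)=2d+\big((\lambda+2d)(w!)^2+1\big)z,\qquad d_0=w,\qquad d_{i+1}=F(d_i),\qquad f(z)=d_w.$$
Start with the whole sleeve. Whenever the current interval has length $d_i$ and has a subinterval of length $d_{i-1}$ with more strands, pass to that subinterval. This happens at most $w-1$ times. We obtain $d\ge w$ and an interval $I$ of length $F(d)$ such that $q(J)=q(I)=:q<w$ for all $J\subseteq I$ of length $d$. Consequently:

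(∗) No component of $L[B_I]$ contains two $J$-strands, for any such $J$.

The *core* of $I$ is obtained by removing $d$ layers at each end. Each component of $L[B_I]$ is a path with both ends in end layers of $I$. If it meets the core, then by (∗) its ends lie on opposite sides. So the components meeting the core are exactly the $I$-strands $R_1,\dots,R_q$. Orient them from left to right.

*Step 2: rerouting at one window.* Fix a window in the core. Let $x_i$ be the first vertex of $R_i$ in its first layer, and $y_i$ the last vertex of $R_i$ in its last layer. The segments $R_i[x_i,y_i]$ contain all vertices of $L$ in the window. By (∗), they stay within $d$ layers of it.

Let $R_i^-$ run along $R_i$ from $x_i$ to its first vertex in the last left layer. Let $R_i^+$ run from its last vertex in the first right layer to $y_i$. Consider the union of these paths, the rails, and the subgraphs induced by the left and right layers. This union respects the gate.

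There are at least $q$ rails. A set of fewer than $q$ vertices therefore misses some $R_i^-$, some left layer, some rail, some right layer and some $R_j^+$. These five sets have a connected union. By Menger's theorem, the union contains $q$ disjoint paths from $\{x_1,\dots,x_q\}$ to $\{y_1,\dots,y_q\}$. They join $x_i$ to $y_{\pi(i)}$ for some permutation $\pi$, and they can replace the segments without meeting the rest of $L$.

*Step 3: undoing the permutation.* Group the windows of the core by $\pi$ and by their position modulo $\lambda+2d$. Replacements in one group use disjoint sets of layers and occur in the same order along every strand. Performing exactly $w!$ of them restores the original pairs of ends, because $\pi^{w!}$ is the identity.

So every gate in a group with at least $w!$ members is respected by a rerouting. At most $(\lambda+2d)(w!)^2$ windows lie in smaller groups. By the choice of $F$, some interval of length $z$ in the core contains none of them. ∎

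**Lemma 6 (cutting lemma).** For every $a$ there are constants $p$ and $c$ with the following property. Given a sleeve of length $p$ in $G$ with at most $a$ apices, one can compute in polynomial time $D\subseteq E(G[B])$ and $Y\subseteq B$ with $|Y|\le c$ such that:

1. $Y$ meets every $B_1$–$B_p$ path in $G[B]-D$.
2. If $\Gamma$ arises from $G$ by deleting and then adding elements that do not touch $B$, then $\Gamma\in\mathcal H\iff\Gamma-D\in\mathcal H$.

Note that part 2 allows apices to be deleted.

*Proof.* We first extend Lemma 5 to a subdivision $M$ of a graph of bounded size. Regard the apices in $M$ as additional branch vertices. Removing the branch vertices leaves a linkage with boundedly many paths. A long interval has a long subinterval containing no branch vertex and no end of this linkage, and Lemma 5 applies there once the apices and branch vertices are deleted. Thus, for $\ell$ depending only on the size bound and $a$:

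(∗∗) Every interval $I$ that is long enough in terms of $z$ has a subinterval of length $z$ such that, for each $\ell$-gate in it, $M$ can be rerouted within $B_I$ to respect that gate. The branch vertices stay fixed.

Divide the sleeve into a left, a middle and a right interval. Choose the left and right lengths so that, by (∗∗), any subdivision of a member of $\mathcal F$ can be rerouted to respect a gate $g$ on the left and a gate $g'$ on the right. We fix the middle length below.

Let $R_{g,g'}$ be the region between two such gates. It consists of the $Q$-side of $g$, the $P$-side of $g'$, and all layers between the two windows. If $M\subseteq\Gamma$ respects both gates, every edge of $M$ leaving this region is open or goes to an apex.

Call a vertex of $M[R_{g,g'}]$ *special* if it is a branch vertex of $M$ or an end of such a leaving edge. There are boundedly many special vertices, and $M[R_{g,g'}]$ is a subdivision of a graph on them. Label each special vertex by its neighbourhood in $A$ in the graph $G$. If it is an end of an open edge, also label it by its identity. A *pattern* is a labelled graph of this kind and size, together with $g$ and $g'$.

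The number of patterns is bounded independently of the middle length. For each pattern realized by some subdivision in $G[R_{g,g'}]$, fix one realization.

Apply (∗∗) to these realizations in turn, each time inside the subinterval obtained for the previous one. If the middle interval has a large enough constant length, we obtain one gate $g^*$ in it that every realization can be rerouted to respect. A gate with this property can be found by trying all gates and using (T3).

Let $D$ be the closed edges of $g^*$, and let $Y$ contain one end of each open edge. Part 1 is immediate.

For part 2, suppose $\Gamma\notin\mathcal H$. Take a subdivision $M\subseteq\Gamma$ of a member of $\mathcal F$, rerouted to respect some $g$ and $g'$. Replace $M[R_{g,g'}]$ by a realization of the same pattern that respects $g^*$. The labels allow every leaving edge to be reattached. We get a subdivision of the same graph in $\Gamma-D$, so $\Gamma-D\notin\mathcal H$. The other implication holds because $\mathcal H$ is minor-closed. ∎

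## 4. Patches

An *$r$-patch* in $G$ with apex set $A$ is a family of disjoint nonempty connected *cells* $V_{x,y}\subseteq V(G)\setminus A$, for $1\le x,y\le r$, such that

- horizontally or vertically consecutive cells are adjacent;
- if $1<x,y<r$, every neighbour of $V_{x,y}$ lies in $A$ or in one of the eight surrounding cells.

We identify a patch with the union of its cells. A square subarray is a *subpatch*. The *rings* of a patch are its concentric square frames of cells. A ring together with $A$ separates the cells it surrounds from the rest of $G$.

Consecutive rings form a sleeve. If Lemma 6 is applied to this sleeve, the component of $G-D-Y-A$ containing the surrounded cells lies within those cells and the sleeve.

**Corollary 7.** For every $a$ there is $r_0(a)$ with the following property. In an $r_0(a)$-patch with at most $a$ apices, one can find in polynomial time a nonempty edge set $D$ such that $\Gamma\in\mathcal H\iff\Gamma-D\in\mathcal H$ whenever $\Gamma$ arises from $G$ by deleting and then adding elements that do not touch the patch.

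*Proof.* Take $r_0=2p+c+1$ and apply Lemma 6 to the outer $p$ rings. The middle columns give $c+1$ disjoint paths across this sleeve, so $D\ne\emptyset$. ∎

The next lemma is a form of the flat wall theorem with the running time we need.

**Lemma 8.** Given a $K_h$-minor-free graph $G$ and $r$, in time $O^*(2^{O(r)})$ one can find either a tree decomposition of width $O(r)$, or an $r$-patch with at most $a_0$ apices that induces a graph of treewidth $O(r)$.

*Proof.* Suppose the treewidth of $G[U]$ exceeds a large constant times $s$. We first construct an $s$-patch of $G$, with apex set $A$ of size at most $a_0$, such that:

(†) Every cell meets $U$, and every connected set avoiding $A\cup U$ meets at most one cell.

Find a wall in $G[U]$ by (T5), and apply (T6) in $G$ to obtain $A$ and a flat subwall $W$. Give the vertices of $W$ their usual grid coordinates. The subdividing vertices of an edge all receive the coordinates of one fixed end.

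Let $Q$ be a path in $G-A$ between $u,v\in V(W)$, otherwise disjoint from $W$, where $u$ is at coordinate distance at least 20 from the border. We claim that $u$ and $v$ differ by less than 20 in each coordinate.

Otherwise, take a horizontal or vertical path of $W$ midway between them. It extends along the outer cycle to a path between opposite corners in two ways, Z-shaped and S-shaped. One of the two avoids $v$, and both avoid $u$. In the rest of $W$, the vertices $u$ and $v$ are joined to the other two corners, on opposite sides of this path. Adding $Q$ contradicts (T6).

Now take an $s\times s$ array of $20\times20$ coordinate squares away from the border. Each induces a connected part of $W$. Add each component of $G-A-V(W)$ that is adjacent to a square to one such square. By the claim, the resulting sets form a patch, and (†) holds.

To prove the lemma, put $r'=r+2(a_0+1)$. By (T5) and the construction with $U=V(G)$, we either finish or obtain an $r'$-patch with apex set $A$. Let $U$ be its central $r$-subpatch. If (T5) shows that $G[U]$ has treewidth $O(r)$, return $U$.

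Otherwise construct an $(a_0+2)r'$-patch satisfying (†) for $U$, with apex set $A'$. One of the $a_0+1$ old rings around $U$ avoids $A'$, so it meets at most one new cell. Among $a_0+2$ disjoint new $r'$-subpatches, one avoids both this ring and $A$. It is connected and meets $U$, so it lies strictly inside the ring. It therefore has fewer vertices than the old $r'$-patch. Repeat with it. There are at most $n$ repetitions. ∎

## 5. Counting equivalence classes

Call $(G,Z)$ *tame* if $Z\subseteq V(G)$ contains three pairwise disjoint, possibly empty, sets $X_1,X_2,X_3$ such that each $G-X_i$ is $K_h$-minor-free. Tameness survives deleting edges and enlarging $Z$.

**Lemma 9.** Let $(G,Z)$ be tame.

(a) If $Z'\subseteq Z$ and $K_1,\dots,K_m$ are disjoint connected sets in $G-Z$, each with at least $4\alpha$ neighbours in $Z'$, then $\sum_i|N(K_i)\cap Z'|\le2\alpha|Z'|$.

(b) The graph $G[Z]$ has $O(|Z|)$ edges. For fixed $b$, the components of $G-Z$ with at most $b$ neighbours have $O(|Z|+1)$ distinct neighbourhoods.

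*Proof.* (a) Contract each $K_i$. Count the edges to $Z'\setminus X_1$ in $G-X_1$, and those to $Z'\cap X_1$ in $G-X_2$. By (T2), the sum $\sigma$ satisfies $\sigma\le2\alpha m+\alpha|Z'|\le\sigma/2+\alpha|Z'|$.

(b) Every pair of vertices avoids some $X_i$, so $G[Z]$ has at most $3\alpha|Z|$ edges.

Define a graph $J$ on $Z$ by making each neighbourhood in question a clique. Let $Z'\subseteq Z\setminus X_i$. Take a maximal matching between the components in question and the pairs in $Z'$ contained in their neighbourhoods. The matched pairs form a minor of $G-X_i$, so there are at most $\alpha|Z'|$ of them. By maximality, every edge of $J[Z']$ lies in the neighbourhood of a matched component.

It follows that $J[Z']$ has at most $3\alpha b^2|Z'|$ edges for every $Z'\subseteq Z$. So $J$ has bounded degeneracy, and hence $O(|Z|+1)$ cliques. ∎

**Lemma 10.** Let $(G,Z)$ be tame, let $W\subseteq V(G)$, and let $r$ exceed a sufficiently large constant. Let $U$ be a component of $G-Z$ with $|N(U)|\le r$ and $|U\cap W|\le r$. In time $O^*(2^{O(\sqrt r)})$ one can find $D\subseteq E(G[U\setminus W])$ and $Z_U\subseteq U$ with $|Z_U|=O(\sqrt r)$ such that:

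1. $G-S\equiv_{Z\setminus S}G-D-S$ whenever $V(S)\subseteq W$.
2. Every component of $G[U]-D-Z_U$ has at most $r/2$ neighbours in $G-D$ and at most $r/2$ vertices in $W$.

*Proof.* The graph $G[U]$ is $K_h$-minor-free. Apply Lemma 8 to it, asking for a patch of order $O(\sqrt r)$ that contains $2r$ disjoint subpatches of order $r_0(a_0+4\alpha)$.

Suppose a patch is returned. At most $r$ of the subpatches meet $W$. By Lemma 9(a), at most $r/2$ have $4\alpha$ or more neighbours in $N(U)$. Any other subpatch avoids $W$ and is a patch of $G$ with at most $a_0+4\alpha$ apices. Delete the edges that Corollary 7 gives for it, which preserves property 1. Repeat until Lemma 8 returns a tree decomposition of $G[U]-D$ of width $O(\sqrt r)$.

Consider the connected sets of $G[U]-D$ that have more than $r/4$ neighbours in $N(U)$ or more than $r/4$ vertices in $W$. By Lemma 9(a), at most $8\alpha+4$ of them are pairwise disjoint. By (T7), a set $Z_U$ of size $O(\sqrt r)\le r/4$ meets them all. This gives property 2. ∎

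**Proposition 11.** Let $(G,T)$ be tame and $N=|T|+k+1$. The graphs $G-S$ with $|S|\le k$ and $S\cap T=\emptyset$ lie in $2^{O(N)}$ classes of $\equiv_T$.

*Proof.* Let $j_0$ be a large constant, $b=2^{j_0}$ and $m_j=2^{\lceil j/4\rceil}$. Let $J>j_0$ be least with $2^J\ge2Nm_J$, and put $m=m_J$.

We encode any sequence $S_1,\dots,S_m$ of deletion sets in $O(mN)$ bits, so that a decoder knowing $G$, $T$ and $k$ can recover the class of every $G-S_i$. If there are $\nu$ classes, this gives $\nu^m\le2^{O(mN)}$, as required.

*The decomposition.* At level $j=J,J-1,\dots,j_0$, the sequence is divided into *batches* of $m_j$ consecutive sets. These divisions are nested. For a batch, let $W$ be the union of its sets $V(S_i)$, so $|W|\le2Nm_j$.

Each batch has a state $(G',Z)$, where $G'$ is a spanning subgraph of $G$ and $Z\supseteq T$. A component of $G'-Z$ is *light* if it has at most $b$ neighbours in $G'$, and *heavy* otherwise. We maintain three invariants at level $j$:

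- $G'-S\equiv_T G-S$ for every $S$ in the batch.
- Every heavy component has at most $2^j$ neighbours and at most $2^j$ vertices in $W$.
- $|Z|\le2N$.

The state $(G,T)$ satisfies them at level $J$.

At level $j>j_0$, call a heavy component *active* if it has more than $2^{j-1}$ neighbours or more than $2^{j-1}$ vertices in $W$. Apply Lemma 10 with $r=2^j$ to each active component $U$, delete $D$, and add $Z_U$ to $Z$. The sub-batches at level $j-1$ inherit the resulting state. The first two invariants persist.

By Lemma 9(a), there are at most $(4\alpha N+2Nm_j)/2^{j-1}$ active components. So $Z$ grows by
$$O\big(Nm_j2^{-j}\cdot2^{j/2}\big)=O(N2^{-j/4}),$$
with a constant independent of $j_0$. For large $j_0$, the sum over all $j>j_0$ is at most $N$. This proves the third invariant. At level $j_0$ every component is light.

*Shared messages.* The *skeleton* of a state consists of

- the graph $G'[Z]$;
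- a list giving the neighbourhood of each heavy component;
- the set of distinct neighbourhoods of light components.

Vertices of $Z\setminus T$ are named only by their order of insertion. By Lemma 9, a skeleton has total size $O(N)$. The decoder knows the initial skeleton.

For each batch at level $j>j_0$, we describe how its skeleton changes. We write one bit per heavy component to say whether it is active. For each active $U$, we write $|Z_U|$ and list the new edges, heavy neighbourhoods and light neighbourhoods arising from $U$. Each new light neighbourhood is listed only once in the message.

Every vertex mentioned for $U$ lies in $N(U)\cup Z_U$. The decoder knows this set, and it has size at most $2^{j+1}$. So each mention costs $O(j)$ bits, and the whole message costs $O(jN)$ bits.

*Private messages.* Let $S$ be one of the $S_i$, with final state $(G',Z)$. Write which vertices and edges of $G'[Z]$ belong to $S$.

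For each light neighbourhood $Y$, let $G'_Y$ consist of $Y$, all components with neighbourhood $Y$, and their edges to $Y$. Write the profile of $(G'_Y-S,\,Y\setminus S)$. This takes $O(N)$ bits in total.

The decoder takes $G'[Z]-S$ and attaches, for each $Y$, a fixed graph of constant size with the stated profile. The result is equivalent to $G'-S$, and hence to $G-S$.

The total length of the messages is
$$\sum_{j=j_0+1}^{J}\frac{m}{m_j}\,O(jN)+m\cdot O(N)=O(mN),$$
because $\sum_j j2^{-j/4}$ converges. ∎

The proof also gives an algorithmic form of the linear-size representatives of [2].

**Corollary 12.** Given $G\in\mathcal H$ and $T$, a graph with $O(|T|+1)$ vertices that is $\equiv_T$-equivalent to $G$ can be computed in time $O^*(2^{O(|T|)})$.

*Proof.* Run the encoder and decoder with $k=0$ and all $X_i$ empty. Here $2^J=O(N^{4/3})$, so every call to Lemma 10 meets the time bound. ∎

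**Proof of Theorem 2.** Put $N=|T|+k+1$. We may assume that no set $S$ under consideration contains both an edge and one of its ends.

The *trace* of $S$ on a vertex set $Y$ is the set of elements of $S$ that lie in $G[Y]$. If $|Y|=O(N)$, there are $2^{O(N)}$ possible traces. Indeed, once $S\cap Y$ is chosen, $G[Y\setminus S]$ must have at most $\alpha|Y|+k$ edges, since $G-S\in\mathcal H$.

Set $Y_0=T$. For $i=1,2,3$, split each current family of sets $S$ according to the trace on $Y_{i-1}$. In each part, choose a member $S_i$ and put
$$X_i=V(S_i)\setminus Y_{i-1},\qquad Y_i=Y_{i-1}\cup X_i.$$
Finally, split according to the trace on $Y_3$. This gives $2^{O(N)}$ parts.

Fix a part, with common trace $R$ on $Y_3$. Every element of $S_i$ belongs to $R$ or touches $X_i$. So $G-R-X_i$ is a subgraph of $G-S_i\in\mathcal H$. Hence $(G-R,\,Y_3\setminus R)$ is tame. By Proposition 11, this part yields $2^{O(N)}$ classes with boundary $Y_3\setminus R$, and therefore also with the smaller boundary $T$. ∎

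## 6. Dynamic programming

To use Theorem 2, we must test equivalence without listing all classes.

**Lemma 13.** For $G_1,G_2\in\mathcal H$ with boundary $T$ of size $t$, one can test $G_1\equiv_TG_2$ in time $O^*(2^{O(t)})$.

*Proof.* For bounded $t$ the profiles determine the answer, so let $t$ be large. By Corollary 12, assume both graphs have $O(t)$ vertices and edges. By symmetry, it suffices to decide whether some $C$ satisfies $G_1\cup C\in\mathcal H$ and $G_2\cup C\notin\mathcal H$.

Suppose such a $C$ exists, and let $M\subseteq G_2\cup C$ be a subdivision of $H\in\mathcal F$. Delete from $C$ everything outside $M\cup T$, and suppress its non-branch vertices outside $T$. Both properties of $C$ persist. Now $C$ has at most $h$ vertices outside $T$. Guess their number, and add them to $T$ as isolated vertices of both graphs. We are then looking for a set of edges on $T$.

Guess $H$ and the positions of its branch vertices. For each $e\in E(H)$, guess the vertex set $V_e$ of its path and the set $E_e$ of edges of that path in $G_2$. The sets $V_e$ may overlap only in common ends. There are $2^{O(t)}$ guesses.

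For each guess, we seek multisets $C_e$ of edges on $V_e\cap T$ such that

- the vertices of odd degree in $E_e+C_e$ are exactly the two ends of $e$;
- the simple graph $G_1+\bigcup_eC_e$ belongs to $\mathcal H$.

For the correct guess these exist. Conversely, the first condition gives a path between the ends of $e$ inside $V_e$. So any such multisets give a subdivision of $H$ in $G_2+\bigcup_eC_e$. Parities outside $T$ can be checked directly from the guess.

The graph $G_1+\bigcup_eC_e$ must have pathwidth $O(\sqrt t)$ by (T2). We build it along a path decomposition of that width. A state records

- the forgotten vertices and the current bag;
- for each bag vertex and each $e$, its degree parity in $C_e$;
- a graph on $O(\sqrt t)$ vertices that is equivalent to the part built so far, with the bag as boundary.

There are $2^{O(t)}$ states, since the last item has an adjacency matrix of $O(t)$ bits.

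A move introduces a new vertex with its $G_1$-edges to the bag, adds a permitted edge of some $C_e$ inside the bag, or forgets a vertex. A vertex may be forgotten only when its parities are correct and all its $G_1$-neighbours have been introduced. After a move, discard the result if its graph is not in $\mathcal H$. Otherwise shrink the graph by Corollary 12.

The multisets exist exactly when a state with all vertices forgotten is reachable. ∎

A *representative family* for $(G,T,\Omega,k)$ is defined as follows. Consider the sets $S\subseteq\Omega\setminus T$ with $|S|\le k$ and $G-S\in\mathcal H$. For each $\equiv_T$-class attained by the graphs $G-S$, the family contains one smallest such $S$.

**Proposition 14.** A representative family can be computed in time $O^*(2^{O(\mathrm{tw}(G)+|T|+k)})$.

*Proof.* Using (T5), take a nice tree decomposition with nodes that introduce edges and with an empty root bag. Add $T$ to every bag. For a node with bag $\beta$ and subgraph $G_\beta$ below it, and for each $R\subseteq(\beta\cap\Omega)\setminus T$, we store a representative family for $G_\beta-R$ with boundary $\beta\setminus R$.

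Form candidates from the children's families. At a new edge, keep it or, if permitted, delete it. At a forgotten vertex, use the entries for both of its statuses, adding it to the set if it was deleted. At a join, take all pairwise unions. At a new vertex, copy the entries.

Discard candidates that are too large or leave a graph outside $\mathcal H$. Use Lemma 13 to keep one smallest candidate in each class.

Equivalence is preserved by each of these operations, so the stored families are representative by induction. By Theorem 2, each has size $2^{O(|\beta|+k)}$. ∎

## 7. Proof of Theorem 1

Assume $k\ge1$. We use iterative compression [20]: add the vertices one at a time, maintaining a solution $S$ for the subgraph induced so far. Then $V(S)$ together with the next vertex is a set $X_0$ of size at most $2k+1$ whose removal leaves a graph in $\mathcal H$. So we may assume that the input graph $G_0$ comes with such a set.

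We describe a procedure that reads an advice string. It never returns a wrong solution, and on a yes-instance it succeeds for some string of $O(k)$ bits. We run it on all such strings.

### The procedure

We maintain an instance $(G,\Omega,k')$ with $k'\le k$, and a vertex set $X$ with $G-X\in\mathcal H$ and $X\cap\Omega=\emptyset$. We use two operations.

- To *freeze* a vertex set, remove from $\Omega$ all elements touching it.
- To *absorb* a vertex set, read from the advice which of its vertices in $\Omega$ to delete. Delete them and decrease $k'$ accordingly. Add its other vertices to $X$ and remove them from $\Omega$.

Start with $X=\emptyset$ and absorb $X_0$.

A connected set in $G-X$ is *rich* if it has at least $2\alpha$ neighbours in $X$. If a graph has a solution of size at most $k$ containing no vertex of $X$, then
$$\text{it has at most }|X|+2k\text{ disjoint rich sets.}\tag{1}$$
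Indeed, the solution touches at most $2k$ of them. If $m$ others remain, (T2) gives $2\alpha m\le\alpha(m+|X|)$.

Put $a=a_0+2\alpha$. Take $p,c$ from Lemma 6 and $r_0$ from Corollary 7 for this $a$. Set
$$K=a_0+c+1,\qquad x=2k+1+(4k+1)(K-1),\qquad s=x+4k+1.$$
A *tile* is a subpatch of order $\rho$, where $\rho=O(k)$ is fixed in Rule 1.

Repeatedly apply Lemma 8 to $G-X$ with $r=2(K\rho+2ps)+3=O(k)$. We will have $|X|\le x$. So if a tree decomposition is returned, then $\mathrm{tw}(G)=O(k)$, and Proposition 14 solves the instance.

Otherwise we get a patch in one component of $G-X$. We may assume that its apex set $A$ lies in that component. One of two rules applies.

**Rule 1: some tile is not rich.** This tile is a patch of $G$ whose apex set $A'$ consists of $A$ and its neighbours in $X$. Thus $|A'|\le a$. Divide its outer $(2k+1)p$ rings into $2k+1$ sleeves $B^i$ of length $p$. Call the remaining cells the *centre*.

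For each $i$, let $D_i,Y_i$ be given by Lemma 6, and put $T_i=Y_i\cup A'$. Let $U_i$ be the component of $G-D_i-T_i$ that contains the centre. It lies within the tile. Let $G_i$ have vertex set $U_i\cup T_i$ and all edges of $G-D_i$ touching $U_i$. Then $\mathrm{tw}(G_i)=O(k)$. Let $\Omega_i$ consist of the elements of $\Omega$ that touch $U_i$ but not $B^i$.

For each $i$ and each $R\subseteq T_i$, compute a representative family for $(G_i-R,\,T_i\setminus R,\,\Omega_i,\,k)$. Mark all vertices touched by members of these families.

Since $|T_i|\le a+c$, there are $O(1)$ members for each $i$. So $O(k^2)$ vertices are marked, with a constant independent of $\rho$. Choose $\rho=O(k)$ so that the centre contains more disjoint $r_0$-subpatches than this. Freeze one that has no marked vertex, and delete the edges that Corollary 7 gives for it.

**Rule 2: all tiles are rich.** Take two disjoint nonadjacent subpatches of order $K\rho+2ps$. Each consists of $s$ sleeves of length $p$ around a centre that contains $K$ disjoint tiles. Call a sleeve *usable* if its vertex set is not rich. It is then a sleeve in $G$ with at most $a$ apices.

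Read from the advice one of the two subpatches, and a positive integer $j$ in a self-delimiting code of length $O(1+\log j)$. Take the $j$-th usable sleeve of that subpatch, counting from the inside, and apply Lemma 6 to it. Freeze the sleeve, delete $D$, and absorb $A\cup Y$.

Abort if the advice is invalid or runs out, if $k'$ becomes negative, or if Rule 2 is called more than $4k+1$ times. This ensures $|X|\le x$. Each use of Rule 1 deletes an edge, so a run takes time $O^*(2^{O(k)})$.

### Correctness

**Soundness.** Edges are removed by Lemma 6 or Corollary 7 only from frozen regions. Hence any solution of the current instance, together with the vertices deleted by advice, solves the original instance.

**Rule 1 preserves solvability.** Let $S$ be a solution. It does not touch some $B^i$. Put $R=S\cap T_i$, and replace the elements of $S$ touching $U_i$ by their representative for $(i,R)$.

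The resulting set $S'$ is no larger, and $G-D_i-S'\in\mathcal H$. It does not touch $B^i$, so $G-S'\in\mathcal H$ by Lemma 6. Within $U_i$ it touches only marked vertices. It therefore remains a solution after the rule.

**Advice for Rule 2.** Follow a solution $S$, updating it as above whenever Rule 1 is used. When absorbing a set, delete exactly its vertices in $S$.

In Rule 2, choose the subpatch touched by fewer elements of $S$. By (1), at least $s-x-2k=2k+1$ of its sleeves are usable. Choose the innermost usable sleeve that $S$ does not touch. What remains of $S$ solves the new instance.

After the rule, let $U_{\mathrm{in}}$ be the component of $G-X$ containing the cells surrounded by the chosen sleeve. It lies within the chosen subpatch. The other subpatch lies in a different component $U_{\mathrm{out}}$. Each of these components contains $K$ disjoint rich tiles.

**Rule 2 is used at most $4k+1$ times.** Maintain a list of disjoint sets, each a union of current components of $G-X$. Initially the list is empty. When Rule 2 acts in a component, remove the listed set containing it, if there is one, and add $U_{\mathrm{in}}$ and $U_{\mathrm{out}}$.

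After $n'$ uses, the list has at least $n'$ sets. Each contains $K$ disjoint sets that are rich in $G_0$ with respect to the current $X$. By soundness, $G_0$ has a solution containing no vertex of $X$. So (1) gives
$$Kn'\le|X|+2k\le4k+1+(K-1)n',$$
and $n'\le4k+1$.

**The advice has length $O(k)$.** Apart from the integers $j$, this now follows immediately.

For a component $U$ of $G-X$, let $\sigma(U)$ be the number of elements of the current solution touching it. Each element touches at most one component. Define
$$\Phi=\sum_U\Big(\sigma(U)-\sqrt{\sigma(U)}\Big)\in[0,k].$$
The function $\sigma-\sqrt\sigma$ is nondecreasing and superadditive on the nonnegative integers. Rule 1 changes the solution within one component without enlarging it, and then possibly splits that component. So Rule 1 does not increase $\Phi$.

Suppose Rule 2 acts in a component of value $\sigma$, and let $\tau=\sigma(U_{\mathrm{in}})$ afterwards. Our choice of subpatch gives $\tau\le\sigma/2$. Thus $\Phi$ drops by at least
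$$\sqrt\tau+\sqrt{\sigma-\tau}-\sqrt\sigma\ \ge\ \tfrac12\sqrt\tau.$$

We may assume throughout that $S$ contains no edge incident with one of its vertices. The $j-1$ skipped usable sleeves then lie in $U_{\mathrm{in}}$ and are all still touched. An element touches at most two sleeves, so $j\le2\tau+1$. Writing $j$ therefore costs $O(1+\sqrt\tau)$ bits. Over all uses of Rule 2, this sums to $O(k)$. ∎

## 8. Proof of Theorem 3

Suppose all graphs in $\mathcal H$ have treewidth at most $\eta$. Fix a hypothetical solution $F\subseteq E(G)$. Its *witness sets* are the components of $(V(G),F)$. Let $\Pi(Z)$ be the partition that they induce on a vertex set $Z$.

The following lemma extends the colouring method of [9, 15].

**Lemma 15.** Given $Z$ of size $O(k)$, one can list in time $O^*(2^{O(k)})$ a family of partitions of $Z$ that contains $\Pi(Z)$.

*Proof.* Take a rooted tree decomposition of $G/F$ of width at most $\eta$. Mark the root. For every witness set meeting $Z\cup V(F)$, mark one node whose bag contains it. Close the marked nodes under lowest common ancestors. There are $O(k)$ marked nodes. Let $Y$ be the union of their bags.

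Colour $Y$ from the top down with $2\eta+2$ colours, so that each marked bag, together with the bag of its nearest marked ancestor, has no repeated colour. This is possible because the previously coloured vertices of the first bag all lie in the second.

Each component of unmarked nodes is adjacent to at most two marked nodes, and if there are two, one is the nearest marked ancestor of the other. Hence two distinct vertices of $Y$ joined by a path with interior outside $Y$ have different colours.

Pull this colouring back to $G$, where it colours $O(k)$ vertices. In any extension to $V(G)$, every witness set is monochromatic, and no monochromatic path joins two different witness sets in $Y$. So the monochromatic components induce exactly $\Pi(Z)$ on $Z$.

Universal sets [19], applied to the bits of the colours, give $O^*(2^{O(k)})$ colourings of $V(G)$ that realize every assignment on any set of this size. ∎

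**Decomposing the graph.** Since $G-V(F)\in\mathcal H$, Theorem 1 finds a set $X$ with $|X|\le2k$ and $G-X\in\mathcal H$. Guess $\Pi(X)$ using Lemma 15.

We now build a protrusion decomposition as in [12], counting parts instead of vertices. The argument for (1), applied in $G/F$, shows that $G-X$ has only $O(k)$ disjoint connected sets adjacent to at least $2\alpha$ parts. By (T7), $O(k)$ bags of a width-$\eta$ tree decomposition of $G-X$ meet all such sets. Close their nodes under lowest common ancestors. Let $Z$ consist of $X$ and the resulting bags.

Then $|Z|=O(k)$. Guess $\Pi=\Pi(Z)$ using Lemma 15. Every component of $G-Z$ is adjacent to at most $b=2\alpha+2\eta+2$ parts of $\Pi$.

Group the components by their sets of adjacent parts. At most $2k$ components meet $V(F)$, and Lemma 9(b) applies to the others in $G/F$. So there are $O(k)$ groups. Reject guesses that violate any of these bounds.

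**Two conditions.** Let $\widehat G$ be obtained from $G$ by identifying each part of $\Pi$ to a vertex. Choose a root in each part, and let $Q$ be an auxiliary tree on the roots. Call $F'\subseteq E(G)$ *valid* if $|F'|\le k$ and

- (a) $\widehat G/F'\in\mathcal H$, and $F'$ merges no two parts;
- (b) $Z$ lies in one component of $F'\cup Q$.

For correct guesses, $F$ is valid. Conversely, a valid $F'$ connects every vertex of $Z$ to a root by (b), and by (a) this is the root of its own part. Hence $G/F'=\widehat G/F'\in\mathcal H$.

**Finding a valid set.** For each group, take a nice tree decomposition of width at most $\eta$, with empty root bag, of the union of its components. Add $Z$ to every bag, and introduce each edge touching the group exactly once within its decomposition. Join these decompositions, and introduce the edges of $G[Z]$ at the top.

At a node with bag $Z\cup\beta$, a *partial solution* is a set of at most $k$ edges introduced below it that merges no two parts. For each group processed wholly or partly below the node, consider its subgraph of $\widehat G$ after contracting the partial solution. Its boundary comes from the at most $b$ adjacent parts and, for an unfinished group, from $\beta$. The *state* of the partial solution records, for each such group, which boundary vertices have been merged and the resulting profile.

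There are $2^{O(k)}$ states. Profiles remain interchangeable when boundary vertices are identified. So if two partial solutions have the same state, any set of further edges satisfies (a) with both or with neither.

For (b) we use the rank-based theorem of Bodlaender, Cygan, Kratsch and Nederlof [3], which builds on [6]. Given a family $\mathcal A$ of weighted partitions of a set $U$, it computes in time $|\mathcal A|\,2^{O(|U|)}$ a subfamily of size at most $2^{|U|}$. For every partition $q$, if some member of $\mathcal A$ has a one-block join with $q$, the subfamily contains such a member of minimum weight.

At each node, form candidates from the children's tables in the usual way. For each state and each $\beta'\subseteq\beta$, apply this theorem to the connectivity partitions that the candidates induce on $Z\cup\beta'$, weighted by number of edges. Keep a candidate for each selected partition. The tables have size $2^{O(k)}$.

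To see that this is safe, suppose a candidate $F_1$ and a set $F_2$ of edges not introduced below the node form a valid set. Let $\beta'$ consist of the vertices of $\beta$ connected to $Z$ in $F_1\cup F_2\cup Q$. The partitions induced on $Z\cup\beta'$ by $F_1$ and by $F_2\cup Q$ have a one-block join. Some retained $F_1'$ has the same state, is no larger, and also has a one-block join with the second partition. Then $F_1'\cup F_2$ is valid.

By induction, the root table contains a valid set if one exists. There are $O^*(2^{O(k)})$ guesses, and each is processed in time $O^*(2^{O(k)})$. ∎
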